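\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmd}[thm]{Reminder}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\PP{\mathbb P}
\def\Af{\mathbb A}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
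\def\fq{{\mathfrak q}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\lra{\longrightarrow}

\begin{document}

\title[Local cohomology in large characteristic]{Local cohomology, $F$-modules and composition factors in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a local cohomology module, possibly iterated, of a polynomial ring with respect to ideals defined over the integers. It is shown that, for all but finitely many primes $p$, its $D$-module composition factors in characteristic $p$ can be matched with distinct composition factors in characteristic $0$, in such a way that supports correspond. Hence reduction modulo a large prime cannot increase the length, create an associated prime, or increase a Lyubeznik number. The method has two further consequences in large characteristic. Every $F$-pure centre of the reduction of a log canonical pair is the reduction of a log canonical centre. Also, for a smooth projective family, the monodromy representation on \'etale cohomology modulo $p$ has length at most that of the complex monodromy representation.
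\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\bf Introduction}

The purpose of this paper is to compare the local cohomology modules of a complex polynomial ring with those of its reductions to prime characteristic, and to apply the method of comparison to centres of $F$-purity, to monodromy modulo $p$, and to Lyubeznik numbers.

Let $\fa$ be an ideal of $\Z[X] = \Z[X_1,\ldots,X_n]$, and let $K$ be an algebraically closed field. The module $H^j_{\fa}(K[X])$ is seldom finitely generated, but it has finite length over the ring $D$ of $K$-linear differential operators. G. Lyubeznik used this fact in \cite{Lyu93} to establish finiteness properties in characteristic $0$. In characteristic $p$, following work of C. Huneke and R. Y. Sharp \cite{HS}, he proved it in \cite{Lyu97} by means of his theory of $F$-modules. M. Katzman and Sharp \cite{KS} turned that theory into an algorithm for Lyubeznik numbers in characteristic $p$, and they drew attention to an example where their answer agrees with the answer in characteristic $0$. One would like to know how the two theories are related in general.

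The relationship cannot be one of equality: R. Hartshorne and R. Speiser \cite{HaSp} showed that the vanishing of $H^j_{\fa}(\overline{\FF}_p[X])$ can depend on whether an elliptic curve is supersingular at $p$. Nor do the usual semicontinuity arguments apply, for the modules are not finitely generated over the polynomial ring, and $D$ is not a finitely generated algebra in characteristic $p$. B. Bhatt, M. Blickle, Lyubeznik, A. K. Singh and W. Zhang \cite{BBLSZ} proved that $H^j_{\fa}(\Z[X])$ has $p$-torsion for only finitely many $p$, so that vanishing in characteristic $0$ implies vanishing for large $p$. Katzman, L. Ma, I. Smirnov and Zhang \cite{KMSZ} bounded the length in terms of the degrees of generators of $\fa$. They, and T. Bitoun \cite{Bit}, computed lengths for isolated singularities, where a direct comparison with characteristic $0$ is possible. Related work includes \cite{Dodd}, \cite{DW} and \cite{HW}.

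Our main result, Theorem \ref{main}, requires no hypothesis on $\fa$. It shows that
\[
\operatorname{length}_D H^j_{\fa}(\overline{\FF}_p[X]) \;\leq\; \operatorname{length}_D H^j_{\fa}(\CC[X]) \quad \mbox{for all $p \gg 0$}.
\]
More precisely, there is an injection from the composition factors on the left, counted with multiplicity, to those on the right, such that the support of each factor is the reduction of the support of its image. The same is true for iterated local cohomology modules. We have not found this inequality in the literature even for principal ideals.

The proof has two ingredients. The first is that a Cartier operator divides degrees by $p$. This idea goes back to G. W. Anderson \cite{And}; it was developed in \cite{BMS} and \cite{Bli13}, and bounds independent of $p$ for related invariants appear in \cite{MZ}. In Sections \ref{car} and \ref{mod} we use it to show that all $D$-submodules, in all large characteristics, are generated inside the reductions of one finitely generated free module. A lemma from Section \ref{red} then allows us to lift their generators to characteristic $0$. The second ingredient is that a Cartier operator annihilates derivatives. Consequently, a differential equation between the lifted generators forces an inclusion between the original submodules, so that a strict chain lifts to a strict chain. This argument is in Section \ref{comp}. The reduction of the Bernstein--Sato equation modulo $p$ by M. Musta\c{t}\u{a}, S. Takagi and K.-i. Watanabe \cite{MTW} is an earlier use of a differential equation in this spirit.

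Section \ref{cen} concerns a log canonical pair. K. Schwede \cite{Sch10} proved that its log canonical centres reduce to centres of $F$-purity. The comparison between multiplier ideals and test ideals \cite{Tak} identifies the union of the proper centres of $F$-purity for large $p$, but it leaves open the possibility of further centres inside that union. Theorem \ref{centres} excludes this: for large $p$, on the locus where the reduction is sharply $F$-pure, the two kinds of centre coincide.

Section \ref{mon} concerns a smooth projective family. Theorem \ref{monodromy} shows that, for large $p$, the geometric monodromy representation on the \'etale cohomology with coefficients in $\overline{\FF}_p$ of the reduction modulo $p$ has length at most that of the complex monodromy representation. We deduce that, for every family of $g$-dimensional Abelian varieties with Zariski dense monodromy in $\mathrm{Sp}_{2g}$, the monodromy on the $p$-torsion points in large characteristic $p$ contains $\mathrm{SL}_g(\FF_p)$. Results of this type are known for particular moduli spaces, beginning with work of J. Igusa: see \cite{Igu}, \cite{Eke} and \cite{AP}. For general families, M. D'Addezio \cite{DA} has described the algebraic $p$-adic monodromy groups, but these do not determine the image modulo $p$.

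The final Section \ref{lyu} draws the conclusions about associated primes and Lyubeznik numbers, and gives examples. We do not give an explicit bound for the exceptional primes. Nor do we determine which composition factors survive at a given prime: the examples show that this depends on arithmetic.

\section{\bf Reduction to prime characteristic}
\label{red}

\begin{ntn}
Throughout, $A$ will denote a finitely generated $\Z$-subalgebra of $\CC$ over which the complex objects under discussion are defined, and $\N$ the set of positive integers. A {\em point\/} of $A$ is a ring homomorphism $s : A \lra k$, where $k = \overline{\FF}_p$ for some prime $p$ (which depends on $s$). The subscripts $s$ and $\CC$ indicate base change to $k$ and to $\CC$. We set $R_A = A[X_1,\ldots,X_n]$, so that $R_s$ and $R_{\CC}$ are polynomial rings over $k$ and $\CC$.

A statement holds {\em for general $s$\/} if there is a non-zero $a \in A$ such that it holds whenever $s(a) \neq 0$. A set $\Sigma$ of points is {\em dense\/} if $\bigcap_{s \in \Sigma} \Ker s = 0$. Thus either a statement holds for general $s$, or it fails on a dense set. If a dense set is a finite union of subsets, then one of them is dense.

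To {\em enlarge\/} $A$ is to replace it by a finitely generated subalgebra $A'$ of $\CC$ that contains it, and to extend scalars accordingly. Unless otherwise stated, a set of points is then replaced by the set of all extensions of its members to $A'$.
\end{ntn}

\begin{rmd}
\label{generic}
We shall use the following standard facts: see \cite[Proposition 5.23]{AM} and \cite[\S\S 6.9, 8, 9]{EGA}.
\begin{enumerate}
\item If $0 \neq a' \in A'$, then a general point of $A$ extends to a point of $A'$ that does not annihilate $a'$. Hence dense sets remain dense on enlargement, and we may enlarge $A$ when proving that a statement holds for general $s$. General points exist in all sufficiently large characteristics.
\item A finitely generated module over a finitely generated $A$-algebra becomes free over $A$ after inversion of a non-zero element of $A$. An element of a free $A$-module that vanishes at a dense set of points is zero.
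\item For given coherent sheaves on $A$-schemes of finite type, the formation of kernels, images, annihilators, Hom sheaves and higher direct images under projective morphisms commutes with passage to a general $s$. Smoothness, irreducibility, and inclusions between given closed subsets hold over $\CC$ if and only if they hold for general $s$, and if and only if they hold on a dense set.
\end{enumerate}
\end{rmd}

The next lemma says that vectors chosen arbitrarily in different characteristics can be assumed to come from one vector in characteristic $0$.

\begin{lem}
\label{lift}
Let $V$ be a finitely generated free $A$-module, let $\Sigma$ be a dense set of points, and choose $v(s) \in V_s$ for each $s \in \Sigma$. Then there exist an enlargement $A'$, an element $v \in V \otimes_A A'$ and a dense set $\Sigma'$ of points of $A'$ such that each $s' \in \Sigma'$ restricts to a point $s \in \Sigma$ for which $v_{s'} = v(s)$.
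\end{lem}

\begin{note}
By taking a direct sum of copies of $V$, we can apply the lemma to several vectors at once.
\end{note}

\begin{proof}
Take $V = A^r$. The coordinates of $v(s)$ extend $s$ to a homomorphism $s' : A[Y_1,\ldots,Y_r] \lra k$. The intersection of the kernels of these maps is a radical ideal; let $\fp_1,\ldots,\fp_t$ be its minimal primes. As it meets the domain $A$ in $0$, we can assume that $\fp_1 \cap A = 0$. Then $A' := A[Y]/\fp_1$ can be embedded in $\CC$ over $A$. Let $v$ be the image of $(Y_1,\ldots,Y_r)$, and let $\Sigma'$ consist of those $s'$ that annihilate $\fp_1$.

Choose $b' \in (\fp_2 \cap \cdots \cap \fp_t) \setminus \fp_1$. Each $s'$ annihilates some $\fp_i$. Therefore, if $b \in A[Y]$ is annihilated by all members of $\Sigma'$, then $bb'$ is annihilated by every $s'$, and so $b \in \fp_1$. Thus $\Sigma'$ is dense.
\end{proof}

\section{\bf Preparatory results about Cartier operators and $F$-modules}
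\label{car}

In this section, $k = \overline{\FF}_p$ and $R = k[X_1,\ldots,X_n]$. We write $q = p^e$, and $\alpha < q$ means that all entries of the multi-index $\alpha$ lie between $0$ and $q-1$. The monomials $X^{\alpha}$ with $\alpha < q$ form a basis for $R$ over its subring $R^q$ of $q$th powers.

\begin{defi}
A {\em Cartier module\/} is an $R$-module $M$ with an additive map $C : M \lra M$ such that $C(r^pm) = rC(m)$ for all $r \in R$ and $m \in M$. A Cartier operator on a sheaf is defined in the same way. If a submodule $P$ of $M$ has generators $m_i$, then $C^e(P)$ is the submodule generated by the $C^e(X^{\alpha}m_i)$ with $\alpha < q$.

We say that a finite-dimensional $k$-subspace $V$ of $M$ is {\em absorbing\/} if, for each $m \in M$ and all sufficiently large $e$, we have $C^e(X^{\alpha}m) \in V$ for all $\alpha < p^e$.
\end{defi}

\begin{rmk}
\label{stable}
Suppose that $V$ is absorbing and that $P$ is a finitely generated submodule of $M$. Then $C^e(P)$ is generated by its intersection with $V$ for all $e \gg 0$. In particular, if $C^e(P) \subseteq P$ for some $e \in \N$, then the descending chain $(C^{et}(P))_{t \in \N}$ becomes stationary.
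\end{rmk}

The following is a projective version of the degree estimates in \cite{And} and \cite{Bli13}. What matters to us is that the subspace does not depend on the Cartier operator. We use $H$ to denote the hyperplane $\PP^n \setminus \Af^n$.

\begin{lem}
\label{absorb}
Let $g : Y \lra \PP^n_k$ be a projective morphism, and let $\cF$ be a coherent sheaf on $Y$ with a Cartier operator. Then the image of $H^0(Y,\cF \otimes g^*\cO((n+1)H))$ in $M := H^0(g^{-1}(\Af^n),\cF)$ is absorbing.
\end{lem}

\begin{proof}
Let $M_a$ be the image of $H^0(Y,\cF \otimes g^*\cO(aH))$. These finite-dimensional spaces form an ascending chain with union $M$, and $X_iM_a \subseteq M_{a+1}$. The projection formula for the Frobenius morphism gives $C^e(M_{qa}) \subseteq M_a$. If $m \in M_a$, $q \geq a$ and $\alpha < q$, then $X^{\alpha}m \in M_{q(n+1)}$, and so $C^e(X^{\alpha}m) \in M_{n+1}$.
\end{proof}

\begin{rmd}
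\label{nil}
(See Blickle--B\"ockle \cite{BB}.) A Cartier module is {\em locally nilpotent\/} if each of its elements $m$ satisfies $C^e(Rm) = 0$ for $e \gg 0$. This property passes to submodules and quotients, and also to extensions, because $C^e(Rm)$ is finitely generated. A homomorphism of Cartier modules is a {\em nil-isomorphism\/} if its kernel and cokernel are locally nilpotent. It follows that a chain map consisting of nil-isomorphisms induces nil-isomorphisms on cohomology.

The image of an absorbing subspace under a nil-isomorphism is absorbing. This follows from the formula $C^{e+e'}(X^{\beta + p^e\gamma}m) = C^{e'}(X^{\gamma}C^e(X^{\beta}m))$, on choosing $e$ so that the finitely many elements $C^e(X^{\beta}m)$ with $\beta < p^e$ lie in the image of the homomorphism.
\end{rmd}

\begin{rmd}
\label{Fmod}
(See Lyubeznik \cite[\S\S 1, 5]{Lyu97}.) Let $\cM$ be an $F$-module over $R$. This amounts to an additive map $\Phi : \cM \lra \cM$, with $\Phi(rm) = r^p\Phi(m)$, such that for each $e$ every $m \in \cM$ has a unique expression
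\[
m = \sum_{\alpha < q} X^{\alpha}\Phi^e(m_{\alpha}).
\]
The ring of differential operators of $R$ is $D = \bigcup_e D^{(e)}$, where $D^{(e)} = \End_{R^q}(R)$. An operator $\delta \in D^{(e)}$ acts on $\cM$ by $\delta m = \sum \delta(X^{\alpha})\Phi^e(m_{\alpha})$.

Take $e = 1$ and define $C(m) = m_{(p-1,\ldots,p-1)}$. This makes $\cM$ into a Cartier module, and for every $e$ we have $m_{\alpha} = C^e(X^{(q-1,\ldots,q-1)-\alpha}m)$. Write $\partial_i = \partial/\partial X_i$. Since $X_i^{p-1}$ does not occur in $\partial_i(X^{\alpha})$ for $\alpha < p$,
\begin{equation}
\label{kill}
C(\partial_im) = 0 \quad \mbox{for all $m \in \cM$ and all $i$}.
\end{equation}

The ring $R$ is an $F$-module with $\Phi(r) = r^p$. A localization $\cM_g$ is an $F$-module with $\Phi(m/g^t) = \Phi(m)/g^{pt}$. On it, $C(m/g^{pt}) = C(m)/g^t$, and $\partial_i$ acts by the quotient rule. All these structures pass to local cohomology modules by way of \v{C}ech complexes.
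\end{rmd}

The next lemma is a form of Frobenius descent: compare \cite{ABL}.

\begin{lem}
\label{descent}
Let $\cM$ be an $F$-module. Then $N \mapsto C(N)$ is an automorphism of the ordered set of $D$-submodules of $\cM$, and $C(DP) = DC(P)$ for every $R$-submodule $P$.
\end{lem}

\begin{proof}
Set $P^{[q]} = R\Phi^e(P)$; this consists of those $m$ for which all the $m_{\alpha}$ lie in $P$. It is stable under $D^{(e)}$, and $C^e(P^{[q]}) = P$. Since $\Phi^eC^e$ is the action of an element of $D^{(e)}$, we have $D^{(e)}P = (C^e(P))^{[q]}$. Hence $N$ is a $D$-submodule if and only if, for every $e$, it has the form $P^{[p^e]}$ for some $P$. It follows that $N \mapsto C(N)$ and $N \mapsto N^{[p]}$ preserve the set of $D$-submodules and are mutually inverse on it. For such an $N$, we have $P \subseteq N$ if and only if $C(P) \subseteq C(N)$, and this gives the last claim.
\end{proof}

The relationship between $D$-submodules and submodules stable under a power of Frobenius was studied by Blickle in \cite{Bli03}. Over $\overline{\FF}_p$ there is a short argument that also locates generators.

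\begin{prop}
\label{periodic}
Let $\cM = \cM_0 \otimes_{k_0} k$, where $k_0$ is a finite subfield of $k$ and $\cM_0$ is an $F$-module over $k_0[X]$. Suppose that $\cM$ has an absorbing subspace $V$. Then every $D$-submodule $N$ of $\cM$ is generated over $D$ by $N \cap V$, and satisfies $C^e(N) = N$ for some $e \in \N$. In particular, $\cM$ has length at most $\dim_k V$ over $D$.
\end{prop}

\begin{proof}
Suppose first that $N$ has finitely many generators $m_i$ over $D$. After a finite extension of $k_0$, they lie in $\cM_0$. By \ref{descent}, $C^e(N)$ is generated over $D$ by the $C^e(X^{\alpha}m_i)$ with $\alpha < p^e$. For $e \gg 0$, these lie in $V \cap \cM_0$, which is a finite set. Thus there are only finitely many modules $C^e(N)$. Since $C$ is injective on $D$-submodules, $C^e(N) = N$ for some $e \in \N$, and hence for arbitrarily large $e$. Therefore $N$ is generated by $N \cap V$.

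An arbitrary $N$ is a sum of finitely generated $D$-submodules. It is therefore generated by $N \cap V$, and so is itself finitely generated.
\end{proof}

\section{\bf Iterated local cohomology modules have coherent models}
\label{mod}

\begin{ntn}
\label{T}
Let $\cT$ be a composition of finitely many functors, each of which is either a local cohomology functor $H^j_{\fa}$, for an ideal $\fa$ of $R_A$, or localization at an element of $R_A$. Set
\[
\cM(A) = \cT(R_A), \qquad \cM(\CC) = \cT(R_{\CC}), \qquad \cM(s) = \cT(R_s).
\]
The natural maps from $\cM(A)$ to $\cM(\CC)$ and to $\cM(s)$ commute with the $X_i$ and the $\partial_i$. The module $\cM(\CC)$ is the direct limit of the $\cM(A')$ over all enlargements $A'$; hence any equation in $\cM(\CC)$ holds in some $\cM(A')$.

Let $D_{\CC}$ be the Weyl algebra $\CC\langle X_i,\partial_i\rangle$. By \cite{Lyu93}, $\cM(\CC)$ is a holonomic $D_{\CC}$-module, and so has finite length. Each $\cM(s)$ is an $F$-module, and it is extended from the finite field $s(A)$.
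\end{ntn}

Katzman and Sharp \cite{KS} obtain a generating morphism for a local cohomology module of an $F$-module from a root of that $F$-module. Roots vary with $p$ in an uncontrolled way, and so we shall instead use Koszul cohomology, as in \cite{Lyu97} and \cite{BBLSZ}, and retain the nilpotent kernels at every stage.

\begin{prop}
\label{model}
There exist a coherent sheaf $\cL$ on $\PP^n_A$ and an $R_A$-homomorphism
\[
\iota : L := H^0(\Af^n_A,\cL) \lra \cM(A)
\]
such that, for general $s$, the sheaf $\cL_s$ has a Cartier operator for which the induced map $\iota_s : L_s \lra \cM(s)$ is a nil-isomorphism.
\end{prop}

\begin{proof}
When $\cT$ is the identity, take $\cL = \omega_{\PP^n_A/A}$ with the usual Cartier operators, and identify $L$ with $R_A$ by means of $dX_1 \wedge \cdots \wedge dX_n$.

Suppose that $\cL$ and $\iota$ have been found for $\cT$, and let $\fa$ be generated by polynomials $g_1,\ldots,g_r$ of degree at most $d$. For $J \subseteq \{1,\ldots,r\}$, set $g_J = \prod_{i \in J} g_i$ and $\cL_J = \cL \otimes \cO(|J|dH)$. The $\cL_J$ form the Koszul complex $\mathcal K^{\bullet}$ of $\cL$ with respect to the sections $g_i$ of $\cO(dH)$. Over $\Af^n_A$, the maps $m \mapsto \iota(m)/g_J$ form a chain map to the \v{C}ech complex of $\cM(A)$.

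Give $(\cL_J)_s$ the Cartier operator $C_J(m) = C(g_J^{p-1}m)$. This is defined on the whole of $\PP^n_k$, because $g_J^{p-1}m$ is a section of $\cL_s \otimes \cO(p|J|dH)$. The formula $C(g_i^pm) = g_iC(m)$ shows that the differentials of $\mathcal K^{\bullet}_s$ commute with these operators, and so does the above chain map.

We claim that each map $m \mapsto \iota_s(m)/g_J$ is a nil-isomorphism. If $m$ is in its kernel, then $g_J^tm \in \Ker \iota_s$ for some $t$, and so $C_J^e(R_sm) = C^e(g_J^{q-1}R_sm) = 0$ for $q = p^e \gg 0$. If $u \in \cM(s)$ and $t \in \N$, then
\[
C^e(R_su/g_J^t) = C^e(g_J^{q-t}R_su)/g_J \subseteq \iota_s(L_s)/g_J \quad \mbox{for $e \gg 0$}.
\]
This proves the claim. By \ref{nil} and \ref{generic}(3), the $j$th cohomology sheaf of $\mathcal K^{\bullet}$ serves for $H^j_{\fa} \circ \cT$. The sheaf $\cL_{\{1\}}$ serves for the localization of $\cT$ at $g_1$.
\end{proof}

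\begin{cor}
\label{uniform}
After enlargement of $A$, there is a finitely generated free $A$-module $V$, with an $A$-linear map $V \lra L$, such that the images of $V_s$ in $L_s$ and in $\cM(s)$ are absorbing for general $s$.
\end{cor}

\begin{proof}
Take $V = H^0(\PP^n_A,\cL \otimes \cO((n+1)H))$, and use \ref{generic}, \ref{absorb} and \ref{nil}.
\end{proof}

\section{\bf Composition factors in large characteristic come from characteristic zero}
\label{comp}

We shall use two elementary facts that hold in every characteristic. Both follow from the observation that the $\fb$-torsion submodule of a $D$-module is a $D$-submodule, for each ideal $\fb$. First, if a $D$-module is generated by a finitely generated submodule over the polynomial ring whose annihilator is $\fb$, then its support is the variety $\Var(\fb)$. Second, the support of a simple $D$-module is closed and irreducible.

\begin{thm}
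\label{main}
Let the notation be as in {\rm \ref{T}}. Let $Z_1,\ldots,Z_{\ell}$ be the supports of the composition factors of the $D_{\CC}$-module $\cM(\CC)$, listed with multiplicity, and enlarge $A$ so that they are defined over it. Then the following holds for general $s$.

If $Q_1,\ldots,Q_l$ are the composition factors of the $D$-module $\cM(s)$, listed with multiplicity, then there is an injection $\nu : \{1,\ldots,l\} \lra \{1,\ldots,\ell\}$ such that
\[
\Supp Q_i = (Z_{\nu(i)})_s \quad \mbox{for all $i = 1,\ldots,l$}.
\]
In particular, $\operatorname{length}_D \cM(s) \leq \operatorname{length}_{D_{\CC}} \cM(\CC)$.
\end{thm}

\begin{note}
Every $F$-submodule is a $D$-submodule, and so the bound also applies to the length of $\cM(s)$ as an $F$-module. If $\cT$ is defined over $\Z$, then $\cM(s)$ depends only on $p$, and we obtain the statement in the Introduction.
\end{note}

\begin{proof}
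Suppose that the conclusion fails at every point of a dense set $\Sigma$. Take $L$, $\iota$ and $V$ from \ref{model} and \ref{uniform}; we can assume that the conclusions of those results hold on $\Sigma$. By \ref{periodic}, the length $l$ of $\cM(s)$ is at most the rank $r$ of $V$, and so we can assume that $l$ is constant on $\Sigma$.

\smallskip
{\em Step 1: passage to finitely generated modules.}
Fix $s \in \Sigma$ and a composition series $0 = N_0 \subset \cdots \subset N_l = \cM(s)$. By \ref{periodic}, there is an $e \in \N$ such that $C^e(N_i) = N_i$ for all $i$. By \ref{stable}, the submodule
\[
P_i := C^{et}\big(\iota_s^{-1}(N_i)\big)
\]
of $L_s$ is independent of $t$ for $t \gg 0$, and it is generated by the images of $r$ elements of $V_s$. We have $C^e(P_i) = P_i$ and $P_{i-1} \subseteq P_i$. As $\Ker \iota_s$ is finitely generated, it is annihilated by a power of $C$; in particular, $P_0 = 0$.

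By \ref{periodic}, the image of $\iota_s^{-1}(N_i)$ generates $N_i$ over $D$. Apply $C^{et}$ and use \ref{descent} to see that $N_i = D\iota_s(P_i)$.

Set $\fq_i = (P_{i-1} : P_i)$. For $c \in R_s$ we have $cP_i = C^{et}(c^{p^{et}}P_i) \subseteq C^{et}(cP_i)$. Therefore
\begin{equation}
\label{test}
C^{et}(cP_i) \subseteq P_{i-1} \mbox{ for some $t$} \quad \Longrightarrow \quad c \in \fq_i.
\end{equation}
If $c$ annihilates the image of $P_i$ in $N_i/N_{i-1}$, then $cP_i \subseteq \iota_s^{-1}(N_{i-1})$, and so (\ref{test}) gives $c \in \fq_i$. The converse is clear. Hence
\[
\Supp(N_i/N_{i-1}) = \Var(\fq_i),
\]
and this set is non-empty and irreducible.

\smallskip
{\em Step 2: lifting the chain.}
Apply Lemma \ref{lift} to the $lr$ elements of $V_s$ that generate $P_1,\ldots,P_l$. After changing $A$ and $\Sigma$, we can assume that they are the reductions of fixed elements of $V$. Let $\mathbf P_i$ be the $R_A$-submodule of $L$ generated by the images of the elements that belong to the indices $1,\ldots,i$, and set $\fb_i = (\mathbf P_{i-1} : \mathbf P_i)$. By \ref{generic}, we can arrange that $L/\mathbf P_i$ and $R_A/\fb_i$ are free over $A$, and that
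\[
(\mathbf P_i)_s = P_i \quad \mbox{and} \quad (\fb_i)_s = \fq_i \qquad \mbox{for all $s \in \Sigma$}.
\]
These properties persist under further enlargement. Let $\cN_i$ be the $D_{\CC}$-submodule of $\cM(\CC)$ generated by the image of $\mathbf P_i$. Thus $0 = \cN_0 \subseteq \cdots \subseteq \cN_l$.

\smallskip
{\em Step 3: the lifted chain is strict.}
We claim that the annihilator in $R_{\CC}$ of the image of $\mathbf P_i$ in $\cN_i/\cN_{i-1}$ is $\fb_iR_{\CC}$. It certainly contains that ideal. Conversely, let $c$ belong to the annihilator. For each of the chosen generators $v$ of $\mathbf P_i$ there is an equation
\[
c\,\iota(v) = \sum_w \delta_{v,w}\,\iota(w) \quad \mbox{in $\cM(\CC)$},
\]
where $w$ runs through the generators of $\mathbf P_{i-1}$ and $\delta_{v,w} \in D_{\CC}$. Enlarge $A$ so that $c$ and the $\delta_{v,w}$ are polynomials in the $X_j$ and $\partial_j$ with coefficients in $A$, and so that these equations hold in $\cM(A)$. They then hold in $\cM(s)$ for every $s \in \Sigma$.

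Multiply such an equation by an arbitrary element of $R_s$, and move all the $\partial_j$ to the left by means of the commutation relations. We find that
\[
\iota_s(cP_i) \subseteq \iota_s(P_{i-1}) + \sum_{j=1}^n \partial_j\cM(s).
\]
It now follows from (\ref{kill}) that $C(cP_i) \subseteq C(P_{i-1}) + \Ker \iota_s$. Hence $C^{et}(cP_i) \subseteq P_{i-1}$ for $t \gg 0$, and (\ref{test}) shows that $c_s \in (\fb_i)_s$. This holds for all $s$ in a dense set, and $R_A/\fb_i$ is free over $A$. Therefore $c \in \fb_i$, and the claim is proved.

Consequently $\Supp(\cN_i/\cN_{i-1}) = \Var(\fb_iR_{\CC})$. This set is non-empty and irreducible, because its reductions at the points of $\Sigma$ are. It is therefore the support of one of the composition factors of $\cN_i/\cN_{i-1}$. By the Jordan--H\"older Theorem, there is an injection $\nu$ such that $Z_{\nu(i)} = \Var(\fb_iR_{\CC})$ for all $i$. For general $s \in \Sigma$, we then have $(Z_{\nu(i)})_s = \Var(\fq_i) = \Supp(N_i/N_{i-1})$. This contradicts the choice of $\Sigma$.
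\end{proof}

\begin{rmk}
\label{sharper}
The modules $\cN_i$ lie in $D_{\CC}\iota(L)$, and so that submodule can replace $\cM(\CC)$ in the theorem. For example, if $0 \neq f \in \Z[X]$, then
\[
\operatorname{length}_D \overline{\FF}_p[X]_f \leq \operatorname{length}_{D_{\CC}} D_{\CC}f^{-1} \quad \mbox{for all $p \gg 0$}.
\]
\end{rmk}

\section{\bf $F$-pure centres in large characteristic are log canonical centres}
\label{cen}

In this section and the next, $C$ will also denote the classical Cartier operator on rational differential forms of top degree on a variety over $k$. It annihilates exact forms and is compatible with separable extensions of the function field. On a smooth variety it preserves regular forms and logarithmic forms, and it commutes with Poincar\'e residues.

\begin{ntn}
\label{Tg}
Let $T$ be a connected smooth complex variety of dimension $d$, let $g : T \lra \Af^n$ be a projective morphism with image $Z$, and let $0 \neq m \in H^0(T,\omega_T)$.
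\end{ntn}

\begin{rmd}
\label{saito}
Let $\cN$ be the zeroth cohomology of the direct image $g_+\omega_T$ of the right $D$-module $\omega_T$. By the Decomposition Theorem \cite{BBD}, \cite{Sai88}, $\cN$ is a semisimple right $D_{\CC}$-module. M. Saito showed that the natural map $H^0(T,\omega_T) \lra \cN$ takes its values in the sum of those simple submodules whose support is $Z$: see \cite[\S 2]{Sai91}. (Indeed, $g_*\omega_T$ is the lowest step of the Hodge filtration, that filtration is compatible with the decomposition by supports, and $g_*\omega_T$ is torsion-free on $Z$.)
\end{rmd}

\begin{lem}
\label{identity}
In the situation of {\rm \ref{Tg}}, let $c \in R_{\CC}$ be a polynomial that does not vanish identically on $Z$. Then $C(R_sm) = C(R_scm)$ for general $s$.
\end{lem}

\begin{proof}
The subquotient $mD_{\CC}/(cm)D_{\CC}$ of $\cN$ is supported on $Z \cap \Var(c)$, and so it is zero by \ref{saito}. Thus $m = (cm)\delta$ in $\cN$, for some $\delta \in D_{\CC}$.

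Restrict to a non-empty affine open subset $U$ of $T$. The zeroth cohomology of the direct image of $\omega_U$ is the cokernel of the map
\[
\Omega^{d-1}(U) \otimes_{R_{\CC}} D_{\CC} \lra \Omega^{d}(U) \otimes_{R_{\CC}} D_{\CC}, \qquad
\eta \otimes \epsilon \mapsto d\eta \otimes \epsilon + \sum_i dX_i \wedge \eta \otimes \partial_i\epsilon.
\]
Hence $m \otimes 1 - cm \otimes \delta$ is the image of a finite sum $\sum_j \eta_j \otimes \epsilon_j$. On applying the operators to a polynomial $r$, we obtain
\[
rm - \delta(r)cm = d\Big(\sum_j \epsilon_j(r)\eta_j\Big).
\]
Enlarge $A$ so that $U$ has a smooth model over which $\delta$, the $\epsilon_j$ and all the forms are defined. The identity then holds for all $r \in R_A$, and hence, by linearity, for all $r \in R_s$. Now apply $C$.
\end{proof}

The points that must be excluded in \ref{identity} depend on $c$. An absorbing subspace allows us to deal with all ideals at once.

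\begin{prop}
\label{nocentre}
In the situation of {\rm \ref{Tg}}, the following holds for general $s$. Let $B$ be the coordinate ring of $Z_s$. Suppose that $e \in \N$ and $\phi : B \lra B$ satisfy $C^e(bm) = \phi(b)m$ for all $b \in B$. Then every non-zero ideal $\fq$ of $B$ with $\phi(\fq) \subseteq \fq$ contains $\phi(B)$.
\end{prop}

\begin{proof}
Extend $g$ to a morphism $\overline g : \overline T \lra \PP^n$, where $\overline T$ is a smooth projective compactification of $T$. As $g$ is proper, $\overline g^{\,-1}(\Af^n) = T$. Let $V = H^0(\overline T_A,\omega \otimes \overline g^{\,*}\cO((n+1)H))$. We can assume that $V$ and $H^0(T_A,\omega)/R_Am$ are free over $A$, that $T_s$ is integral with $m_s \neq 0$, and, by \ref{absorb}, that $V_s$ is absorbing in $H^0(T_s,\omega)$.

Suppose that there is a counterexample $(e,\phi,\fq)$ at each point of a dense set $\Sigma$. Then $\phi \neq 0$. Since $\phi(b^{p^e}b') = b\phi(b')$, the map $\phi$ extends to a surjection of the fraction field of $B$ onto itself. Therefore $C^{et}(\fq m) = \phi^t(\fq)m$ is non-zero for every $t$. By \ref{stable}, there is a non-zero element $v(s) \in V_s \cap \fq m$.

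By \ref{lift}, we can assume that the $v(s)$ are the reductions of one $v \in V$. The class of $v$ in $H^0(T_A,\omega)/R_Am$ vanishes on a dense set, and so $v = cm$ for some $c \in R_A$. As $v \neq 0$, Lemma \ref{identity} applies to $c$. For general $s \in \Sigma$, the image of $c$ in $B$ lies in $\fq$, and therefore $\phi(B) = \phi(cB) \subseteq \fq$. This is a contradiction.
\end{proof}

\begin{rmd}
\label{pairs}
(See Schwede \cite[\S\S 3, 4]{Sch09}.) Let $X = \Spec B$ be a normal variety over $k$, let $\Delta$ be an effective $\mathbb Q$-divisor, and let $K_X$ be the divisor of a rational top form $\omega_0$. Suppose that $N(K_X+\Delta) = \dv(h)$, where $p$ does not divide $N$, and choose $e \in \N$ such that $N$ divides $p^e-1$. The pair $(X,\Delta)$ corresponds to the map $\phi : B \lra B$ given by
\[
\phi(b)\,\omega_0 = C^e\big(h^{(p^e-1)/N}b\,\omega_0\big).
\]
An irreducible closed subset $W$, with prime ideal $\fq$, is a {\em centre of sharp $F$-purity\/} if and only if $\phi(\fq) \subseteq \fq$. The pair is sharply $F$-pure at the generic point of $W$ if and only if $\phi(B) \not\subseteq \fq$. When both conditions hold, we call $W$ an {\em $F$-pure centre}. These notions are local, and so extend to varieties that are not affine. We count the whole variety both as an $F$-pure centre and as a log canonical centre.
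\end{rmd}

\begin{thm}
\label{centres}
Let $X$ be a normal complex variety and let $\Delta$ be an effective $\mathbb Q$-divisor such that $(X,\Delta)$ is log canonical. For general $s$, the $F$-pure centres of $(X_s,\Delta_s)$ are exactly those reductions $Z_s$ of log canonical centres $Z$ of $(X,\Delta)$ at whose generic points $(X_s,\Delta_s)$ is sharply $F$-pure.
\end{thm}

\begin{proof}
By passing to a finite open cover, we can assume that $X$ is affine and that $N(K_X+\Delta) = \dv(h)$, where $K_X = \dv(\omega_0)$. Adjoin an $N$th root $\theta$ of $h$ to $\CC(X)$, and set $\omega = \theta^{-1}\omega_0$. Choose a projective morphism $\mu : Y \lra X$ such that $Y$ is smooth with function field $\CC(X)(\theta)$, and $\dv_Y(\omega)$ has simple normal crossing support.

For a divisorial valuation of $\CC(Y)$, the order of $\omega$ plus $1$ is the product of the ramification index and the log discrepancy of the restricted valuation with respect to $(X,\Delta)$. Hence $\omega$ has at most simple poles, and the log canonical centres are the images under $\mu$ of the strata of its polar divisor: see \cite[Chapter 2]{Kol}. Here a stratum is an irreducible component of an intersection of components of that divisor, and $Y$ itself counts as a stratum. The residue $m_T$ of $\omega$ along a stratum $T$ is a non-zero top form on $T$, and its poles lie on smaller strata.

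For general $s$, let $e$ and $\phi$ be as in \ref{pairs}. Then $C^e(b\omega) = \phi(b)\omega$, and on taking residues we obtain
\begin{equation}
\label{residue}
C^e(b\,m_T) = \phi(b)\,m_T
\end{equation}
for all local sections $b$ of $\cO_{X_s}$. In particular, $\phi$ preserves the ideal of $\mu(T)_s$. This is the known half of the theorem \cite{Sch10}.

For each stratum $T$, cover the complement in $X$ of $\bigcup_{T' \subsetneq T}\mu(T')$ by finitely many affine open sets $U$. Whenever $T \cap \mu^{-1}(U)$ is non-empty, it is projective over $U$, and $m_T$ is regular on it. After embedding $U$ as a closed subset of an affine space, we are in the situation of \ref{Tg}. Take $s$ so general that \ref{nocentre} holds in each of these finitely many situations.

Let $W$ be an $F$-pure centre of $(X_s,\Delta_s)$. Choose a stratum $T$ minimal such that $W \subseteq \mu(T)_s$. The generic point of $W$ lies in $U_s$ for one of the sets $U$ chosen for $T$. Let $B$ be the coordinate ring of $\mu(T)_s \cap U_s$, and let $\fq$ be the ideal of $W$ in $B$. The map induced by $\phi$ on $B$ preserves $\fq$, and its image is not contained in $\fq$. By (\ref{residue}) and \ref{nocentre}, $\fq = 0$. Thus $W = \mu(T)_s$.
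\end{proof}

\section{\bf Monodromy modulo $p$}
\label{mon}

\begin{ntn}
\label{family}
Let $f : Y \lra S$ be a smooth projective morphism, where $S$ is a connected smooth complex variety, and fix $i \geq 0$. Let $\cH = H^i_{\mathrm{dR}}(Y/S)$, with its Gauss--Manin connection, let $E = R^if_*\cO_Y$, and let $\pi : \cH \lra E$ be the natural surjection. For $a \in \N$, let $\ell_a$ be the length, as a connection, of the quotient of $\cH^{\otimes a}$ by the largest subconnection contained in $\Ker \pi^{\otimes a}$. Thus $\ell_1$ is at most the length of the monodromy representation of $\pi_1(S,t)$ on $H^i(Y_t,\CC)$. These lengths are unchanged when $S$ is replaced by a non-empty open subset.

For general $s$, let $K$ be the function field of $S_s$, let $K'$ be its separable closure, and let $G = \operatorname{Gal}(K'/K)$. We are interested in the representation
\[
\Lambda(s) = H^i_{\text{\'et}}(Y_{K'},\FF_p) \otimes_{\FF_p} k
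\]
of $G$. Write $E_{K'}$ and $\cH_{K'}$ for the fibres of $E_s$ and $\cH_s$ over $K'$.
\end{ntn}

\begin{rmd}
\label{AS}
Let $\Phi$ be the Frobenius action on $E_{K'}$. The Artin--Schreier sequence identifies $H^i_{\text{\'et}}(Y_{K'},\FF_p)$ with the set of vectors fixed by $\Phi$, and an $\FF_p$-basis for this set is linearly independent over $K'$. We can therefore regard $\Lambda(s)$ as a $k$-subspace of $E_{K'}$, on which $\Phi$ acts bijectively.

The map $b \mapsto b^p$ is a chain map from the structure sheaf to the de Rham complex. It induces a $p$-linear map $\widetilde\Phi : E_{K'} \lra \cH_{K'}$ with $\pi\widetilde\Phi = \Phi$. The values of $\widetilde\Phi$ are horizontal, because the chain map factors through the de Rham complex relative to $k$. Restrict $\widetilde\Phi$ to the fixed vectors and extend it $k$-linearly. We obtain a map $\sigma : \Lambda(s) \lra \cH_{K'}$, with horizontal values, such that $\pi\sigma$ is the inclusion.
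\end{rmd}

\begin{thm}
\label{monodromy}
Let the notation be as in {\rm \ref{family}}, and fix $a \in \N$. For general $s$, the representation $\Lambda(s)^{\otimes a}$ of $G$ has length at most $\ell_a$. In particular, if the complex monodromy representation is irreducible, then $\Lambda(s)$ is irreducible or zero.
\end{thm}

\begin{proof}
We can assume that $S$ is closed in $\Af^n$ and that $\omega_S$ is trivial; fix a trivialization. Choose a smooth projective compactification $\overline S$ with a morphism $g : \overline S \lra \PP^n$ that extends the embedding, and a projective extension $\overline f : \overline Y \lra \overline S$ of $f$. Work over $A$, and set
\[
\cE = (R^i\overline f_*\cO_{\overline Y})^{\otimes a}, \qquad \cF = \mathcal{H}om(\cE,\omega_{\overline S}), \qquad V = H^0(\overline S,\cF \otimes g^*\cO((n+1)H)).
\]
We can assume that $V$ is free. For general $s$, the sheaf $\cE_s$ has a Frobenius action $\Phi$, and the formula
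\begin{equation}
\label{dual}
(C\psi)(v) = C\big(\psi(\Phi v)\big)
\end{equation}
defines a Cartier operator on $\cF_s$. By \ref{absorb}, $V_s$ is absorbing in $H^0(S_s,\cF_s)$. In the rest of the proof we write $\cH$, $E$, $\pi$, $\sigma$ and $\Lambda$ for the $a$th tensor powers of the objects in \ref{family} and \ref{AS}. Then $\Lambda$ still has a basis of $\Phi$-fixed vectors that are linearly independent over $K'$, and $\sigma$ is still a horizontal lifting of $\Lambda$.

Let $0 = \Lambda_0 \subset \cdots \subset \Lambda_l = \Lambda$ be a composition series. Let $J_j$ be the submodule of $H^0(S_s,\cF_s)$ that consists of those $\psi$ which annihilate $\Lambda_j$. By Galois descent, $K'\Lambda_j$ is defined over $K$, and so it is the common kernel in $E_{K'}$ of the members of $J_j$. The $\Lambda_j$ are defined over a finite subfield of $k$. By \ref{stable}, we can therefore choose $e$ such that, for all $j$, we have $\Phi^e(\Lambda_j) = \Lambda_j$ and $C^e(J_j)$ is generated by elements of $V_s$.

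Formula (\ref{dual}) remains valid for $v \in E_{K'}$. If a top form $\eta$ over $K'$ satisfies $C^e(R_s\eta) = 0$, then $\eta = 0$, because $K'$ is spanned over its $p^e$th powers by the image of $R_s$. Hence, for $v \in \Lambda$,
\[
C^e(J_j) \mbox{ annihilates } v \iff J_j \mbox{ annihilates } \Phi^ev \iff v \in \Lambda_j.
\]
Let $\Psi_j$ be the smallest $K$-subspace of the dual of $\cH_K$ that is stable under the connection and contains $\psi\pi$ for all $\psi \in C^e(J_j)$. If a linear form annihilates a horizontal vector, then so do its derivatives. Thus $\Psi_j$ annihilates $\sigma(v)$ if and only if $v \in \Lambda_j$. It follows that
\[
\Psi_0 \supsetneq \Psi_1 \supsetneq \cdots \supsetneq \Psi_l.
\]

Suppose that $l > \ell_a$ on a dense set $\Sigma$. As $l$ is at most the rank of $E$, we can assume that it is constant on $\Sigma$. By \ref{lift}, we can also assume that $C^e(J_j)$ is generated by the reduction of a fixed finite subset $B_j$ of $V$, where $B_0 \supseteq \cdots \supseteq B_l$. Let $\mathbf\Psi_j$ be the subconnection of the dual of $\cH$ over $\CC(S)$ generated by the $\psi\pi$ with $\psi \in B_j$. It has a basis that consists of iterated derivatives of these generators. The equations that express the generators, and the derivatives of the basis vectors, in terms of this basis remain valid for general $s$. So does the linear independence of the basis. Hence $\dim \mathbf\Psi_j = \dim \Psi_j$ for general $s \in \Sigma$.

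Thus the $\mathbf\Psi_j$ form a strict chain of length $l$. They all annihilate the largest subconnection contained in $\Ker \pi$, and so $l \leq \ell_a$. This contradiction completes the proof.
\end{proof}

\begin{cor}
\label{igusa}
Let $Y \lra S$ be a polarized Abelian scheme of relative dimension $g \geq 2$ over a connected smooth complex variety. Suppose that its monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$. Then, for general $s$, the Abelian variety $Y_K$ is ordinary, and the image $\Gamma$ of $G$ in the automorphism group $\mathrm{GL}_g(\FF_p)$ of $H^1_{\text{\rm \'et}}(Y_{K'},\FF_p)$ contains $\mathrm{SL}_g(\FF_p)$.
\end{cor}

\begin{proof}
Take $i = 1$. Ordinarity follows from a classical type of argument with the Gauss--Manin connection. The primitive part of $\bigwedge^g\cH$ is an irreducible connection, and $\bigwedge^g\pi$ is non-zero on it. After trivialization of $\bigwedge^gE$, this linear form and its derivatives therefore span the dual generically; the same then holds for general $s$. Let $v_1,\ldots,v_g$ be a basis for $E_{K'}$. The $\widetilde\Phi(v_j)$ form a basis for the conjugate filtration in $\cH_{K'}$, which is a Lagrangian subspace. Their exterior product is thus non-zero, primitive and horizontal, and so it is not annihilated by $\bigwedge^g\pi$. Hence the Hasse--Witt determinant is non-zero, and $\dim \Lambda(s) = g$.

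The invariant tensor in $\cH^{\otimes 2}$ lies in $\Ker \pi^{\otimes 2}$, because $\Ker \pi$ is Lagrangian. Hence $\ell_a$ is at most the length of the representation of $\mathrm{Sp}_{2g}$ on traceless tensors of degree $a$. By Weyl's construction \cite[\S 17.3]{FH}, that length is $\sum_{\mu} d_{\mu}$, where $\mu$ runs through the partitions of $a$ with at most $g$ parts and $d_{\mu}$ is the degree of the corresponding character of the symmetric group. For $p > a$, this sum is also the length of $\Lambda(s)^{\otimes a}$ under the algebraic group $\mathrm{GL}_g$. Theorem \ref{monodromy} therefore shows, after twisting by a power of the determinant, that the irreducible representation of $\mathrm{GL}_g$ with any given highest weight remains irreducible under $\Gamma$ for general $s$.

Let $U$ and $U'$ be the irreducible representations of $\mathrm{PGL}_g$ with two given distinct highest weights. For large $p$, the representation $\Hom(U,U')$ is a direct sum of irreducible representations, from a fixed finite list, of dimension greater than $1$. For general $s$ it therefore has no non-zero $\Gamma$-invariants, and so $U$ and $U'$ are not isomorphic under $\Gamma$. Consequently, for a given representation $\rho$ of $\mathrm{PGL}_g$ over $\Z$ and for general $s$, every $\Gamma$-stable subspace of $\rho \otimes k$ is stable under $\mathrm{PGL}_g$.

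M. Larsen and R. Pink \cite[Theorem 0.5]{LP} proved that there is a $\rho$ such that every finite subgroup of $\mathrm{PGL}_g(k)$ with this last property contains a copy of $\mathrm{PSL}_g(q)$ or $\mathrm{PSU}_g(q)$, for some power $q$ of $p$. Comparison of orders shows that the image of $\Gamma$ has index in $\mathrm{PGL}_g(\FF_p)$ bounded in terms of $g$. The simple group $\mathrm{PSL}_g(\FF_p)$ has an element of order $p$, and so has no proper subgroup of index less than $p$. For large $p$ it is therefore contained in the image of $\Gamma$. Since $\mathrm{SL}_g(\FF_p)$ is perfect, it is contained in the commutator subgroup of $\Gamma$.
\end{proof}

\section{\bf Associated primes and Lyubeznik numbers}
\label{lyu}

We return to the notation of \ref{T}. Although each $\cM(s)$ has only finitely many associated primes, that fact places no restriction on how they move with $s$. Theorem \ref{main} does.

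\begin{cor}
\label{ass}
For general $s$, the variety of every associated prime of $\cM(s)$ is the reduction of the variety of an associated prime of $\cM(\CC)$.
\end{cor}

\begin{proof}
Let $\fp_1,\ldots,\fp_{\ell}$ be the prime ideals of $Z_1,\ldots,Z_{\ell}$. Take $s$ so general that \ref{main} holds for $\cT$ and for each $H^0_{\fp_i} \circ \cT$, and that distinct supports occurring in characteristic $0$ have distinct reductions.

Let $\fq$ be an associated prime of $\cM(s)$. Then $H^0_{\fq}(\cM(s))$ has support $\Var(\fq)$, and so it has a composition factor with that support. By \ref{main}, $\Var(\fq) = (Z_i)_s$ for some $i$. By \ref{main} applied to $H^0_{\fp_i} \circ \cT$, the module $H^0_{\fp_i}(\cM(\CC))$ has a composition factor with support $Z_i$. Therefore $\fp_i$ is associated to $\cM(\CC)$.
\end{proof}

\begin{rmd}
\label{lambda}
Let $K$ be an algebraically closed field, let $X \subseteq \Af^n_K$ be defined by an ideal $\fc$, and let $\xi$ be a closed point of $X$ with maximal ideal $\fm$. The module $H^i_{\fm}(H^{n-j}_{\fc}(K[X_1,\ldots,X_n]))$ is a direct sum of copies of the injective envelope of the residue field at $\fm$. The number of copies is the {\em Lyubeznik number\/} $\lambda_{i,j}(\cO_{X,\xi})$: see \cite{Lyu93} and \cite{HS}. That injective envelope is a simple $D$-module, and every $D$-module supported at $\fm$ is a direct sum of copies of it \cite{Lyu00}. Thus $\lambda_{i,j}(\cO_{X,\xi})$ is the $D$-module length of the above module.
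\end{rmd}

\begin{thm}
\label{tables}
Let $X$ be a closed subscheme of $\Af^n_{\Z}$, and write $X_p$ for its fibre over $\overline{\FF}_p$.
\begin{enumerate}
\item If $\eta \in X(A)$, then, for general $s$,
\[
\lambda_{i,j}(\cO_{X_p,\eta_s}) \leq \lambda_{i,j}(\cO_{X_{\CC},\eta}) \quad \mbox{for all $i$ and $j$}.
\]
\item There is a finite subset $\Xi$ of $X(\CC)$ with the following property. For all but finitely many $p$, every closed point $\xi$ of $X_p$ is a specialization of some $\eta \in \Xi$ such that $\lambda_{i,j}(\cO_{X_p,\xi}) \leq \lambda_{i,j}(\cO_{X_{\CC},\eta})$ for all $i$ and $j$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\fc$ and $\fm$ be the ideals of $X$ and $\eta$ in $R_A$. Apply \ref{main} to the functors $H^i_{\fm} \circ H^{n-j}_{\fc}$ for $0 \leq i,j \leq n$, and use \ref{lambda}.

(2) We prove the statement for those $\xi$ that lie over a closed subset $X'$ of $X$, by Noetherian induction on $X'$. We can assume that $X'$ is integral. If it has prime characteristic, we exclude that prime. Otherwise its coordinate ring $A$ can be embedded in $\CC$. Apply (1) to the tautological point $\eta \in X(A)$. This deals with all $\xi$ outside a proper closed subset of $X'$, and the inductive hypothesis deals with the rest.
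\end{proof}

\begin{exs}
These examples indicate the limits of the results.
\begin{enumerate}
\item Some primes must be excluded. If $f = X_1X_2 - 2$, then $K[X_1,X_2]_f$ has length $2$ when the characteristic of $K$ is not $2$, and length $4$ when it is $2$.
\item The inequalities can be strict for every $p$. Let $\fc$ be generated by the $2 \times 2$ minors of a generic $2 \times 3$ matrix. It is well known that $H^3_{\fc}(\CC[X])$ is non-zero and supported at the origin, so that $\lambda_{0,3} \neq 0$ there. In prime characteristic this module vanishes, because the quotient by $\fc$ is Cohen--Macaulay of codimension $2$.
\item Let $f \in \Z[X_1,X_2,X_3]$ define a smooth plane cubic over $\mathbb Q$. Then $D_{\CC}f^{-1}$ has length $3$, by \cite{BS}. For large $p$, the length of $\overline{\FF}_p[X]_f$ is $3$ if the reduction of the curve is ordinary, and $2$ if it is supersingular: see \cite{Bit} and \cite{KMSZ}. Thus the bound in \ref{sharper} is attained for infinitely many $p$, and the survival of a composition factor is an arithmetic question.
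\item Let $f = y^2z - x(x-z)(x-tz)$, and consider the pair $(\Af^4,\dv(f))$. The line $x = y = z = 0$ is a log canonical centre. The map of \ref{pairs} induces on it the map $b\,dt \mapsto C(h_p(t)b\,dt)$, where $h_p$ is the Hasse invariant of the Legendre family. A point of the line is an $F$-pure centre precisely when $h_p$ vanishes there to order $p-1$. Thus, although $h_p$ has unboundedly many zeros as $p$ grows, Theorem \ref{centres} restricts their multiplicities. In this example the zeros are known to be simple, by Igusa's use of the hypergeometric equation; Lemma \ref{identity} supplies the differential equation in the general case.
\end{enumerate}
\end{exs}

\end{document}
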